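\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\title[Fibrations over complete intersections]{On the fibration method over complete intersections of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\numberwithin{thm}{section}
\numberwithin{lem}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\A{\mathbb A}
\def\PP{\mathbb P}
\def\B#1{\mathbf{#1}}
\def\nr{\mathrm{nr}}
\def\sm{\mathrm{sm}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\inv}{inv}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\begin{abstract}
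Let $X\to B$ be a fibration into rationally connected varieties over a number field, where $B$ is a smooth complete intersection. Suppose that the non-split fibres in codimension one lie over a simple normal crossings divisor $D$, and that $\dim B$ is large in terms of the degrees of $B$ and $D$. We show that the Brauer--Manin obstruction controls weak approximation on $X$ whenever it does so on the fibres. Over $\Q$ it suffices that each component of $D$ be smooth. The corresponding statement for zero-cycles holds with no condition on the degenerate fibres.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over a number field $k$. We say that $X$ satisfies (BM) if $X(k)$ is dense in the Brauer--Manin set of $X$. Colliot-Th\'el\`ene \cite{CT03} conjectured that this holds for every rationally connected variety. Suppose that $X$ is geometrically integral and that $\varphi\colon X\to B$ is a dominant morphism with rationally connected generic fibre. The \emph{fibration problem} asks whether (BM) passes from the fibres of $\varphi$ to $X$.

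The difficulty of this problem is governed by the fibres that are not \emph{split}, that is, that contain no geometrically integral open subscheme. For $B=\PP^1$, following work of Skorobogatov \cite{Sk} and Harari \cite{Ha94}, the answer is known to be positive in each of the following situations.
\begin{enumerate}[(i)]
\item The closed points with non-split fibre have total degree at most $2$. This is due to Harpaz, Wei and Wittenberg \cite[Theorem 1.3]{HWW}.
\item One has $k=\Q$ and all closed points with non-split fibre are rational. This is due to Harpaz and Wittenberg \cite[\S 9]{HW} and rests on work of Matthiesen \cite{Ma}.
\end{enumerate}
In both statements (BM) is required of the fibres over all but finitely many rational points. Some further cases are treated in \cite{HWW} and \cite{AW}. For $B=\PP^n$, Harari \cite{Ha94, Ha97} allows non-split fibres over one hyperplane. When they lie over a hypersurface of arbitrary degree $d$, restriction to a general line produces a closed point of degree $d$, and the general results depend on Schinzel's hypothesis or on \cite[Conjecture 9.1]{HW}.

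We solve the problem unconditionally when the base has large dimension. The base need not be a projective space.

\begin{thm}\label{T1}
For every $\delta\ge1$ there is a number $N(\delta)$ with the following property. Let $B$ be a smooth complete intersection in a projective space over a number field $k$, and let $D\subset B$ be a reduced divisor, possibly empty, such that
\[
\deg B\le\delta,\qquad \deg D\le\delta,\qquad \dim B\ge N(\delta).
\]
Suppose that one of the following holds.
\begin{enumerate}[(A)]
\item The divisor $D$ has simple normal crossings.
\item One has $k=\Q$, and each irreducible component of $D$ is smooth outside a closed subset of codimension at least $N(\delta)$.
\end{enumerate}
Let $X$ be smooth, projective and geometrically integral, and let $\varphi\colon X\to B$ be a dominant morphism with rationally connected generic fibre, whose fibres over the codimension one points of $B\setminus D$ are split. If the fibres over the rational points of a dense open subset of $B$ satisfy {\rm(BM)}, then so does $X$.
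\end{thm}

A more general version, for affine bases that may be singular, is given in Theorem~\ref{T6.1}. The number $N(\delta)$ is independent of $k$ and of $\varphi$. In particular, the locus of singular fibres may have any degree, and nothing is assumed about the fibres over $D$ or over points of codimension two.

By a theorem of Borovoi \cite{Bo}, the hypothesis on the rational fibres holds when the generic fibre is birational to a homogeneous space of a connected linear group with connected stabilisers. For such fibrations Theorem~\ref{T1} proves Colliot-Th\'el\`ene's conjecture. A simple example, covered by Theorem~\ref{T6.1}, is the quadric bundle
\[
u_1^2-a(\B x)u_2^2=F(\B x)\big(u_3^2-b(\B x)u_4^2\big).
\]
Here $abF\in k[x_1,\dots,x_n]$ is squarefree, the leading form of $F$ is non-singular, and $n$ is large in terms of $\deg F$. The degrees of $a$ and $b$ are unrestricted.

The condition on the singularities of $D$ cannot be removed without solving the fibration problem over $\PP^1$ in full, as one sees by pulling back along a linear projection $\PP^n\dashrightarrow\PP^1$. For zero-cycles no such condition is needed. Write $\CH_{0,\B A}(X)$ for the product of the groups $\CH_0(X_{k_v})$, taken modulo norms from $\overline{k_v}$ at the archimedean places, and put $\widehat G=\varprojlim G/nG$ for an abelian group $G$. Conjecture (E) of Colliot-Th\'el\`ene, Sansuc, Kato and Saito asserts that the complex
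\[
\widehat{\CH}_0(X)\longrightarrow\widehat{\CH}_{0,\B A}(X)\longrightarrow\Hom(\Br X,\Q/\Z)
\]
is exact.

\begin{thm}\label{T2}
Let $B$ be a smooth complete intersection over a number field $k$ with $\deg B\le\delta$ and $\dim B\ge N(\delta)$. Let $X$ be smooth, projective and geometrically integral, and let $\varphi\colon X\to B$ be a dominant morphism with rationally connected generic fibre. Suppose that there is a dense open subset $B^\circ\subset B$ such that $X_b$ satisfies {\rm(E)} for every finite extension $k'/k$ and every $b\in B^\circ(k')$. Then $X$ satisfies {\rm(E)}.
\end{thm}

For $B=\PP^n$ this is a theorem of Harpaz and Wittenberg \cite{HW}. Other rationally connected bases were considered by Liang \cite{Li2}, under restrictions on the fibres. The closest precedent for Theorem~\ref{T1} is work of Destagnol and Sofos \cite{DS}. They prove Schinzel's hypothesis for a form $F$ in many variables, and deduce weak approximation over $\Q$ for equations expressing $F$ as a norm from fixed cyclic fields. They need far fewer variables than we do, and we make no attempt to estimate $N(\delta)$. The case $D=\varnothing$ is closely related to arithmetic purity of strong approximation, which Zhang \cite{Zh} has recently studied for complete intersections of large dimension.

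Our method is to restrict the fibration to a conic on which the equations of $D$ are constant. Such a conic meets infinity in a subscheme of degree $2$, so that (i) applies to it. The conics through a fixed point are parametrised by a system of polynomials of differing degrees. We show that this system has large rank, and it then satisfies weak approximation by the circle method of Browning and Heath-Brown \cite{BHB}, as extended to number fields by Frei and Madritsch \cite{FM}. Systems obtained by expanding a form along a linear space were studied by Brandes \cite{Br14}, and jointly with an equation of another degree in \cite{Br18}. Lines would not suffice here, since a level set of a definite form contains no real line. It does contain small real ellipses through a general point. Finally, all our conics carry the same fibre over the fixed point. This common fibre plays the role of the section in an argument of Harari \cite[\S 4.3]{Ha94}.

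We treat systems of large rank in \S 2 and the variety of conics in \S 3. In \S\S 4--5 we show that the Brauer--Manin set of $X$ is approximated by the Brauer--Manin sets of its restrictions to conics. Theorems~\ref{T1} and \ref{T2} are deduced in \S 6 and \S 7, respectively.

We use the following conventions. All fields have characteristic zero and all varieties are quasi-projective. A variety is called rationally connected if it is geometrically integral and its smooth projective models are rationally connected over an algebraic closure. Such models are geometrically simply connected, with finitely generated free geometric Picard group and finite geometric Brauer group, and their Brauer group is finite modulo constants. The total space of a fibration with rationally connected base and generic fibre is rationally connected \cite{GHS}. We refer to \cite{Ko96} and \cite{CTS} for these and other standard facts.

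For a smooth geometrically integral variety $Z$ over a number field $k$, we give $Z(k_\Omega)=\prod_vZ(k_v)$ the product topology. The subset orthogonal to the unramified Brauer group $\Br_\nr Z$ is written $Z(k_\Omega)^{\Br}$, and is functorial in $Z$. Property (BM) means that $Z(k)$ is dense in this set. If $Z$ is rationally connected, then $Z(k_\Omega)^{\Br}$ is open and (BM) depends only on the birational class of $Z$.

\section{Systems of large rank}

For a form $H$ in $n$ variables over a field $K$, let $\rho(H)$ be the codimension in $\A^n$ of the set $\nabla H=0$. Thus $\rho(0)=0$, and $\rho(H)=\infty$ for a non-zero linear form. Let $\B f=(f_1,\dots,f_R)$ be polynomials of positive degrees $d_i$ with leading forms $F_i$. We define the \emph{rank} $\rho(\B f)$ as the minimum of $n$ and of all the numbers
\[
\rho\Big(\sum_{d_i=e}\lambda_iF_i\Big),
\]
where $e\ge1$ and the $\lambda_i\in\overline K$ are not all zero. The rank depends only on the leading forms, is unchanged by field extension, and does not decrease on passing to a subsystem.

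We shall often use the following observation, which is proved by intersecting the projective closure with the hyperplane at infinity. If $g_1,\dots,g_l$ have degree at most $e$ and $G_j$ is the homogeneous part of $g_j$ of degree $e$, then
\begin{equation}\label{2.1}
\dim\{g_1=\dots=g_l=0\}\le\dim\{G_1=\dots=G_l=0\}.
\end{equation}
Write $V\subset\A^n$ for the scheme $\B f=0$, and $\overline V\subset\PP^n$ for the scheme defined by the homogenisations $\hat f_i$ of the $f_i$.

\begin{lem}\label{L2.1}
Suppose that $s\ge1$ and $\rho(\B f)\ge2R+s$. Then $\overline V$ is a geometrically integral complete intersection of dimension $n-R$ in which $V$ is dense, and its singular locus has codimension greater than $s$.
\end{lem}

\begin{proof}
Put $\rho=\rho(\B f)$. For $\lambda\neq0$, the leading form of $\sum\lambda_if_i$ is one of the forms in the definition of $\rho$. By \eqref{2.1}, the set $\sum\lambda_i\nabla f_i=0$ has dimension at most $n-\rho$. Letting $\lambda$ vary in $\PP^{R-1}$, we see that the Jacobian of $\B f$ has rank $R$ outside a set of dimension at most
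\[
n-\rho+R-1\le n-R-s-1.
\]
The same holds for $(F_1,\dots,F_R)$, and hence for $(\hat f_1,\dots,\hat f_R)$ on $\PP^n$. Every component of $\overline V$ has dimension at least $n-R$, so $\overline V$ is a complete intersection whose singular locus has codimension greater than $s$. It is therefore geometrically normal and connected, hence geometrically integral. In the same way the cone $F_1=\dots=F_R=0$ has dimension $n-R$, so $\overline V$ does not lie at infinity.
\end{proof}

We need three known results. By Brauer \cite{Brauer} and Birch \cite{Bi64}, any $R$ forms of degree at most $d$ over a $p$-adic field have a common non-trivial zero, once the number of variables exceeds a bound depending only on $d$ and $R$. By Frei and Madritsch \cite{FM}, a smooth geometrically integral projective variety over a number field satisfies the Hasse principle and weak approximation, once its dimension exceeds a bound depending only on its degree. By Colliot-Th\'el\`ene \cite{CT04}, the map $\Br K\to\Br Z$ is bijective for every smooth complete intersection $Z$ of dimension at least $3$ over $K$.

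\begin{lem}\label{L2.2}
There is a function $\rho_0(d,R)>2R$, non-decreasing in each argument, with the following property. If $\B f$ consists of at most $R$ polynomials of degree at most $d$ and $\rho(\B f)\ge\rho_0(d,R)$, then the smooth locus $V^\sm$ has the following properties.
\begin{enumerate}[(a)]
\item It is rationally connected.
\item The map $\Br K\to\Br_\nr V^\sm$ is surjective.
\item If $K$ is a $p$-adic field, then $V^\sm(K)$ is Zariski dense.
\item If $K$ is a number field, then $V^\sm(K)$ is dense in $V^\sm(K_\Omega)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\rho_0=2R+s$, where $s=s(d,R)\ge\max(4,dR)$ is non-decreasing and sufficiently large. We may assume that there are exactly $R$ polynomials. By Lemma~\ref{L2.1} and Bertini's theorem, a general linear space $L$ of dimension $R+s$ meets $\overline V$ in a smooth complete intersection of dimension $s$, lying in the smooth locus of $\overline V$. This section is a Fano variety, and two general points of $\overline V$ lie on such a section. This gives (a). Over a $p$-adic field the section has a rational point, and (c) follows from the implicit function theorem.

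For (d), let points $x_v\in V^\sm(K_v)$ be given at a finite set of places that includes the archimedean ones. Choose linear spaces $L_v$ of dimension $R+s$ that meet $V$ transversally at $x_v$, and approximate them by a general linear space $L$ over $K$. Then $\overline V\cap L$ has points close to the $x_v$, and it has points at all other places by Brauer's theorem. Its degree is at most $d^R$, so the theorem of Frei and Madritsch applies.

For (b), choose a general linear space $L_0$ of dimension $R+3$ over $K$, and put $Z_0=\overline V\cap L_0$. The generic linear space of dimension $R+4$ containing $L_0$ is defined over a purely transcendental extension $K'/K$. It cuts out a smooth complete intersection $Z$ of dimension $4$ over $K'$, which lies in the smooth locus of $\overline V_{K'}$, contains $(Z_0)_{K'}$, and has function field $K(V)$. A class $A\in\Br_\nr V^\sm$ extends to the smooth locus of $\overline V$. Its restrictions to $Z$ and $Z_0$ come from classes $a\in\Br K'$ and $a_0\in\Br K$. These agree on $(Z_0)_{K'}$, so $a=a_0$ in $\Br K'$, and hence $A=a_0$.
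\end{proof}

Property (d) passes to dense open subsets of $V^\sm$. For the rest of the paper we put
\[
\sigma=\rho_0(d,2dR)\qquad\text{and}\qquad\rho_1(d,R)=\sigma+3R.
\]

\section{The conics through a given point}

Throughout this section, $\B f$ consists of at most $R$ polynomials of degree at most $d$ over $K$, and $\rho(\B f)\ge\rho_1(d,R)$. For a polynomial $h$ we write
\[
h(\B a+\B z)=\sum_{e\ge0}h^{(e)}(\B a;\B z),
\]
where $h^{(e)}$ is homogeneous of degree $e$ in $\B z$.

We first show that these Taylor coefficients inherit large rank. This rests on restriction to the diagonal, as in Birch \cite{Bi62}; see also \cite[Lemma 4.2]{La}. Let $H$ be a form of degree $m$. On the diagonal $\B a=\B z$ one has
\begin{equation}\label{3.1}
\nabla_{\B z}H^{(e)}=\binom{m-1}{e-1}\nabla H\qquad\text{and}\qquad\nabla_{\B a}H^{(e)}=\binom{m-1}{e}\nabla H.
\end{equation}
Intersecting a cone in $\A^{2n}$ with the diagonal lowers its dimension by at most $n$. Hence the cone $\nabla_{\B z}H^{(e)}=0$ has codimension at least $\rho(H)$ for $1\le e\le m$, and so does the cone $\nabla_{\B a}H^{(e)}=0$ for $0\le e<m$.

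\begin{lem}\label{L3.1}
Let $e\ge1$, and let $\Psi_1,\dots,\Psi_l$ be forms of degree $e$ in $\B z$, with $l\le R$. For all $\B a$ in a dense open subset of $V$, every form
\[
\Theta(\B a;\B z)=\sum_{d_i>e}\mu_if_i^{(e)}(\B a;\B z)+\sum_{j=1}^l\lambda_j\Psi_j(\B z)\qquad(\mu\ne0)
\]
satisfies $\rho(\Theta(\B a;\cdot))\ge\sigma$.
\end{lem}

\begin{proof}
Fix $\mu\ne0$ and $\lambda$. The polynomial $\sum\mu_if_i$ has degree $m>e$, and its leading form $H$ satisfies $\rho(H)\ge\rho(\B f)$. The entries of $\nabla_{\B z}\Theta$ have degree at most $m-1$ in $(\B a,\B z)$, and their parts of that degree form $\nabla_{\B z}H^{(e)}$. By \eqref{2.1} and \eqref{3.1}, the set $\nabla_{\B z}\Theta=0$ has dimension at most $2n-\rho(\B f)$. If $\rho(\Theta(\B a;\cdot))<\sigma$, its fibre over $\B a$ has dimension at least $n-\sigma+1$. Such $\B a$ therefore form a set of dimension at most $n-\rho(\B f)+\sigma-1$.

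Now let $(\mu:\lambda)$ vary in a projective space of dimension at most $2R-1$. The exceptional $\B a$ form a constructible set of dimension at most
\[
n-\rho(\B f)+\sigma+2R-2<n-R\le\dim V.\qedhere
\]
\end{proof}

Call a point $\B p\in V$ \emph{good} if the forms $f_i^{(e)}(\B p;\B z)$ with $1\le e\le d_i$ are non-zero and constitute a system of rank at least $\sigma$. We have $f_i^{(d_i)}(\B p;\B z)=F_i(\B z)$. Applying Lemma~\ref{L3.1} for each $e$, with the $F_i$ of degree $e$ as the forms $\Psi_j$, we find that the good points contain a dense open subset of $V$.

Fix a good point $\B p\in V(K)$. Let $S$ be the complement in $\PP^1$ of the subscheme $1+t^2=0$. For $m=(\B x,\B z)\in\A^{2n}$ define $\gamma_m\colon S\to\A^n$ by
\[
\gamma_m(t)=\frac{\B p+t\B z+t^2\B x}{1+t^2},
\]
so that $\gamma_m(0)=\B p$ and $\gamma_m(\infty)=\B x$. Put $\Gamma(t)=(\B p+t\B z+t^2\B x,\,1+t^2)$ and expand
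\begin{equation}\label{3.2}
(1+t^2)^{d_i}f_i(\gamma_m(t))=\hat f_i(\Gamma(t))=\sum_{j=1}^{2d_i}c_{ij}(\B x,\B z)t^j.
\end{equation}
The equations $c_{ij}=0$ define the scheme $M\subset\A^{2n}$ of those $m$ for which $\gamma_m$ maps into $V$. As $c_{i,2d_i}=f_i(\B x)$, we have a projection $M\to V$. Its fibre $M_{\B x}$ is defined by the $c_{ij}$ with $j<2d_i$, regarded as polynomials in $\B z$.

\begin{lem}\label{L3.2}
The system defining $M$ has rank at least $\sigma$. The same is true of the system defining $M_{\B x}$, for all $\B x$ in a dense open subset of $V$. In particular, Lemma~\ref{L2.2} applies to these varieties.
\end{lem}

\begin{proof}
Let $\Phi_i$ be the symmetric multilinear form attached to $\hat f_i$. Then
\begin{equation}\label{3.3}
c_{ij}=\sum_{\substack{a+b+c=d_i\\ b+2c=j}}\frac{d_i!}{a!\,b!\,c!}\,\Phi_i\big((\B p,1)^a,(\B z,0)^b,(\B x,1)^c\big),
\end{equation}
where the exponents indicate repeated arguments. As a polynomial in $\B z$, its top-degree part is $f_i^{(j)}(\B p;\B z)$ for $j\le d_i$, and $f_i^{(2d_i-j)}(\B x;\B z)$ for $j>d_i$. The parts of degree $e$ are thus the $f_i^{(e)}(\B p;\B z)$ with $d_i\ge e$ and the $f_i^{(e)}(\B x;\B z)$ with $d_i>e$. Combinations of the former are controlled because $\B p$ is good. All other combinations are controlled by Lemma~\ref{L3.1}, with the former as the $\Psi_j$. This proves the claim for $M_{\B x}$.

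As a polynomial in $(\B x,\B z)$, the top-degree part of \eqref{3.3} is $f_i^{(j)}(\B p;\B z)$ for $j\le d_i$, and $F_i^{(2d_i-j)}(\B x;\B z)$ for $j>d_i$. A non-trivial combination of those of degree $e$ has the shape
\[
\Theta(\B x,\B z)=\Theta_0(\B z)+\sum_{c=1}^eH_c^{(e-c)}(\B x;\B z),
\]
where each $H_c$ is a combination of the $F_i$ of degree $e$. If all $H_c$ vanish, then $\rho(\Theta)\ge\sigma$ since $\B p$ is good. Otherwise let $c$ be maximal with $H_c\ne0$. If $e=1$, then $\Theta$ is a non-zero linear form. If $e\ge2$, observe that $\tau^c\Theta(\tau^{-1}\B x,\B z)$ is a polynomial in $\tau$ whose value at $\tau=0$ is $H_c^{(e-c)}$. The dimension of the singular cone is upper semicontinuous, so \eqref{3.1} gives
\[
\rho(\Theta)\ge\rho(H_c^{(e-c)})\ge\rho(H_c)\ge\sigma.
\]
Both systems have at most $2dR$ members, whence the last assertion.
\end{proof}

\begin{lem}\label{L3.3}
Let $W\subset V$ be a closed subset of codimension at least $2$ that does not contain $\B p$. There is a smooth dense open subset $U\subset M$ such that $U\to V$ is smooth and $\gamma_m(S)\cap W=\varnothing$ for all $m\in U$.
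\end{lem}

\begin{proof}
For a geometric point $m\in M$ consider the linear map
\[
\ell\colon\overline K^n\to\bigoplus_i\overline K[t]_{\le2d_i-2},\qquad \ell(\xi)=\big(\xi\cdot\nabla\hat f_i(\Gamma(t))\big)_i,
\]
where the gradient is taken in the first $n$ variables. By \eqref{3.2}, this is the Jacobian with respect to $\B z$ of the equations of $M_{\B x}$. By Lemmata~\ref{L3.2} and \ref{L2.1} it is surjective on a dense open subset $M^\circ\subset M$.

Let $m\in M^\circ$. Inspecting the leading coefficients shows that $\B x$ is a smooth point of $V$. Hence $M^\circ$ and $M^\circ\to V$ are smooth. The tangent space of $M$ at $m$ consists of the pairs $(\dot{\B x},\dot{\B z})$ with $\ell(\dot{\B z})+t\,\ell(\dot{\B x})=0$.

Now let $t_0\in S(\overline K)\setminus\{0,\infty\}$. Evaluating $\ell$ at $t_0$ shows that $\gamma_m(t_0)$ is a smooth point of $V$. If $\xi$ is tangent to $V$ there, then $\ell(\xi)$ vanishes at $t_0$, so $\ell(\xi)=(t-t_0)\ell(\xi')$ for some $\xi'$. The pair $\dot{\B x}=-\xi'$, $\dot{\B z}=\xi+t_0\xi'$ is tangent to $M$, and the derivative of $m\mapsto\gamma_m(t_0)$ sends it to $t_0\xi/(1+t_0^2)$.

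It follows that the evaluation map $M^\circ\times(S\setminus\{0\})\to V$ is smooth. The inverse image of $W$ thus has dimension less than $\dim M$, and we remove the closure of its projection from $M^\circ$.
\end{proof}

It remains to find real points. We obtain them by smoothing a pair of complex conjugate lines through $\B p$, in the spirit of Koll\'ar's construction \cite{Ko99}.

\begin{lem}\label{L3.4}
Suppose that $K=\R$. Then $M$ has smooth real points $(\B x,\B z)$ with $\B x$ arbitrarily close to $\B p$.
\end{lem}

\begin{proof}
Write $\mathrm i=\sqrt{-1}$ and $\zeta=(1+\mathrm it)/(1-\mathrm it)$, and introduce complex coordinates $\B y,\B y'$ by
\[
\B x=\B p-2(\B y+\B y'),\qquad \B z=2\mathrm i(\B y-\B y').
\]
The point $(\B x,\B z)$ is real exactly when $\B y'=\overline{\B y}$, and
\[
\gamma_m=\B p+(\zeta-1)\B y+(\zeta^{-1}-1)\B y'.
\]
Since $f_i(\B p)=0$, we may write
\[
f_i(\gamma_m)=\sum_{0<|j|\le d_i}b_{ij}(\B y,\B y')(\zeta^j-1).
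\]
The functions $\zeta^j-1$ occurring here and the functions $t^j/(1+t^2)^{d_i}$ with $1\le j\le2d_i$ are two bases of the same vector space. The $b_{ij}$ therefore arise from the $c_{ij}$ by an invertible linear transformation.

For $j\ge1$, Taylor expansion at $\B p$ shows that $b_{ij}$ equals $f_i^{(j)}(\B p;\B y)$ plus terms of degree greater than $j$. The same holds for $b_{i,-j}$ with $\B y'$ in place of $\B y$. Hence
\[
\beta_{ij}(\eta,\eta',\varepsilon)=\varepsilon^{-|j|}b_{ij}(\varepsilon\eta,\varepsilon\eta')
\]
is a polynomial, whose value at $\varepsilon=0$ is $f_i^{(j)}(\B p;\eta)$ for $j>0$ and $f_i^{(-j)}(\B p;\eta')$ for $j<0$.

As $\B p$ is good, Lemma~\ref{L2.1} provides a common zero $\eta_0\in\C^n$ of the forms $f_i^{(j)}(\B p;\cdot)$, $1\le j\le d_i$, at which their Jacobian has full rank. The real implicit function theorem gives, for small real $\varepsilon$, a point $\eta$ near $\eta_0$ with $\beta_{ij}(\eta,\overline\eta,\varepsilon)=0$ for all $j>0$. The equations with $j<0$ follow by conjugation. The complex Jacobian of all the $\beta_{ij}$ with respect to $(\eta,\eta')$ has full rank at $(\eta_0,\overline\eta_0,0)$, and hence also nearby. Thus $\B y=\varepsilon\eta$, $\B y'=\varepsilon\overline\eta$ defines a smooth real point of $M$ for small $\varepsilon\ne0$, and $\B x\to\B p$ as $\varepsilon\to0$.
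\end{proof}

\section{The Brauer group in a family}

In this section $k$ is a number field, $U$ is a smooth geometrically integral $k$-variety, and $\pi\colon Y\to U$ is a smooth projective morphism with rationally connected fibres. We suppose given a smooth projective rationally connected $k$-variety $Z$ and a $U$-morphism
\[
\iota\colon Z\times U\to Y.
\]
Let $\mathcal B$ be the group of those $A\in\Br Y$ for which $\iota^*A$ is the pull-back of a class in $\Br Z$. The next two lemmata adapt arguments of Harari \cite{Ha94, Ha97}, who treats the case in which $Z$ is a point.

\begin{lem}\label{L4.1}
There is a finite subgroup $\Lambda\subset\mathcal B$ such that $\Lambda\to\Br Y_m/\Br k$ is surjective for all $m\in U(k)$ outside a thin set.
\end{lem}

\begin{proof}
Write $\mu=\Q/\Z(1)$. The geometric fibres of $\pi$ are simply connected, so the Leray spectral sequence gives an exact sequence
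\begin{equation}\label{4.1}
H^2(U,\mu)\to H^2(Y,\mu)\to H^0(U,R^2\pi_*\mu)\xrightarrow{\ \partial\ }H^3(U,\mu).
\end{equation}
There are compatible sequences for $Z\times U\to U$ and for each fibre $Y_m$.

By smooth and proper base change, $R^2\pi_*\mu$ corresponds to the $\pi_1(U)$-module $H^2(Y_{\bar\eta},\mu)$, where $\bar\eta$ is a geometric generic point. This module is an extension of the finite group $\Br Y_{\bar\eta}$ by $\Pic(Y_{\bar\eta})\otimes\Q/\Z$. Hence $\pi_1(U)$ acts through a finite quotient $G$. For $m\in U(k)$ outside a thin set, the induced map $\Gal(\bar k/k)\to G$ is surjective. Every Galois invariant element of $H^2(Y_{\bar m},\mu)$ then extends to a global section of $R^2\pi_*\mu$.

Fix such an $m$, and let $\alpha\in H^2(Y_m,\mu)$. Let $\bar\alpha$ be the resulting global section, and put $\beta=\iota_m^*\alpha\in H^2(Z,\mu)$. Write $\beta_U$ for the pull-back of $\beta$ to $Z\times U$. The section $\iota^*\bar\alpha$ and the section defined by $\beta_U$ agree at $m$, and hence everywhere. Therefore $\partial\bar\alpha=\partial\iota^*\bar\alpha=0$, and $\bar\alpha$ lifts to some $\tilde\alpha\in H^2(Y,\mu)$.

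The difference $\iota^*\tilde\alpha-\beta_U$ comes from $H^2(U,\mu)$, so we may adjust $\tilde\alpha$ to make it vanish. The image of $\tilde\alpha$ in $\Br Y$ then lies in $\mathcal B$, and $\tilde\alpha|_{Y_m}-\alpha$ comes from $H^2(k,\mu)$. Since $H^2(Y_m,\mu)$ maps onto $\Br Y_m$, we conclude that $\mathcal B$ maps onto $\Br Y_m/\Br k$.

The group $\Br Y_\eta/\Br k(U)$ is finite and $\mathcal B$ is torsion. We may thus choose a finite subgroup $\Lambda\subset\mathcal B$ having the same image in this group as $\mathcal B$. Suppose that a class in $\Br Y$ comes generically from $a\in\Br k(U)$. As the fibres of $\pi$ are geometrically integral, all residues of $a$ on $U$ vanish. Hence $a\in\Br U$, and the class is constant on each $Y_m$. So $\Lambda$ and $\mathcal B$ have the same image in $\Br Y_m/\Br k$.
\end{proof}

We recall two results of Harari; see \cite[\S 2]{Ha94} and \cite[\S 13.4]{CTS}. Let $Y'$ be a smooth geometrically integral $k$-variety.
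\begin{itemize}
\item[(H1)] If $A\in\Br Y'$ vanishes on $Y'(k_v)$ for all but finitely many $v$, then $A\in\Br_\nr Y'$. The converse also holds.
\item[(H2)] Let $\Lambda\subset\Br Y'$ be a finite subgroup, let $(y_v)\in Y'(k_\Omega)^{\Br}$, and let $T$ be a finite set of places. There is a finite set $T'\supset T$ such that, after changing $y_v$ for $v\in T'\setminus T$, one has $\sum_{v\in T'}\inv_vA(y_v)=0$ for all $A\in\Lambda$.
\end{itemize}

\begin{lem}\label{L4.2}
Suppose that $U(k)$ is dense in $U(k_\Omega)$. Then every open subset of $Y(k_\Omega)$ that meets $Y(k_\Omega)^{\Br}$ also meets $Y_m(k_\Omega)^{\Br}$ for some $m\in U(k)$.
\end{lem}

\begin{proof}
Let $(y_v)\in Y(k_\Omega)^{\Br}$, and let $T$ be a finite set of places at which it is to be approximated. Take $\Lambda$ from Lemma~\ref{L4.1}, and for $A\in\Lambda$ let $\beta_A\in\Br Z$ induce $\iota^*A$. Enlarge $T$ so that, for $v\notin T$, the set $Z(k_v)$ is non-empty and every $\beta_A$ vanishes on it. Apply (H2) to obtain $T'$.

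On a variety satisfying weak approximation, the rational points outside a thin set are still dense \cite[Theorem 3.5.3]{Se}. We may therefore choose $m$ as in Lemma~\ref{L4.1}, arbitrarily close to $\pi(y_v)$ for $v\in T'$. As $\pi$ is smooth, for these $v$ there are points $y_v'\in Y_m(k_v)$ close to $y_v$, with $A(y_v')=A(y_v)$ for $A\in\Lambda$. For $v\notin T'$ choose $y_v'$ in $\iota(Z(k_v)\times\{m\})$. Then $(y_v')$ is orthogonal to $\Lambda$, and hence to $\Br Y_m$.
\end{proof}

\section{The restriction to a conic}

Let $k$ be a number field, and let $V\subset\A^n_k$ be as in \S 3. By a \emph{fibration} over $V$ we shall mean a smooth morphism $\varphi\colon X\to V$, with $X$ smooth and geometrically integral, that is projective with rationally connected fibres over a smooth dense open subset $V^\circ\subset V$. The other fibres may be empty. By Lemma~\ref{L2.2}(a), the variety $X$ is rationally connected. If $\gamma\colon S\to V$ is a morphism with $\gamma(0)\in V^\circ$, then $X_\gamma=X\times_VS$ is again smooth and rationally connected.

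\begin{thm}\label{T5.1}
Let $\varphi\colon X\to V$ be a fibration, and let $W\subset V$ be closed of codimension at least $2$. Let $\gamma$ run over the $k$-morphisms $S\to V\setminus W$ with $\gamma(0)\in V^\circ$. Then the union of the images of the sets $X_\gamma(k_\Omega)^{\Br}$ is dense in $X(k_\Omega)^{\Br}$.
\end{thm}

\begin{proof}
Since $X(k_\Omega)^{\Br}$ is open, it suffices to consider a non-empty open set $\mathcal U=\prod_v\mathcal U_v$ of $X(k_\Omega)$ that is contained in it. Each $\varphi(\mathcal U_v)$ is open in $V^\sm(k_v)$. By Lemma~\ref{L2.2}(d) there is a good rational point $\B p\in V^\circ\setminus W$ that lies in $\varphi(\mathcal U_v)$ for every real place $v$. Form $M$ with this point, and take $U\subset M$ from Lemma~\ref{L3.3}.

Let $Y^\circ=X\times_V(S\times U)$, where $S\times U\to V$ is the evaluation map. This variety is smooth and geometrically integral, and its fibre over $m\in U$ is $X_{\gamma_m}$. By resolution of singularities it is a dense open subset of a smooth variety $Y$ that is projective over $U$. After shrinking $U$, we may assume that $Y\to U$ is smooth, that $X_{\gamma_m}$ is dense in $Y_m$ for all $m$, and that $U$ maps into $V^\circ$.

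The part of $Y^\circ$ over $t=0$ is $X_{\B p}\times U$, so we are in the situation of \S 4. Moreover, $U(k)$ is dense in $U(k_\Omega)$ by Lemmata~\ref{L3.2} and \ref{L2.2}(d). The part of $Y^\circ$ over $t=\infty$ is the smooth geometrically integral variety $Y_\infty=X\times_VU$. Let $q\colon Y_\infty\to X$ be the projection. We claim that
\begin{equation}\label{5.1}
q\big(Y_\infty(k_\Omega)^{\Br}\big)\cap\mathcal U\neq\varnothing.
\end{equation}

Let $V'\subset V^\circ$ be a dense open subset, contained in the image of $U$, over which the conclusion of Lemma~\ref{L3.2} holds. Put $X'=\varphi^{-1}(V')$. The fibre of $q$ over $P\in X'$ is a dense open subset of $M_{\varphi(P)}$, taken over the residue field of $P$. By Lemma~\ref{L2.2}(c), we have
\begin{equation}\label{5.2}
X'(k_v)\subset q(Y_\infty(k_v))\qquad\text{for every place $v$ that is not real.}
\end{equation}
In particular, $\mathcal U_v$ meets $q(Y_\infty(k_v))$ for these places. For real $v$, Lemma~\ref{L3.4} gives a smooth point $(\B x,\B z)\in M(k_v)$ with $\B x\in\varphi(\mathcal U_v)$. Since $M$ is geometrically integral, a small displacement moves this point into $U(k_v)$, and again $\mathcal U_v$ meets $q(Y_\infty(k_v))$. Hence there is a point $y\in Y_\infty(k_\Omega)$ with $q(y)\in\mathcal U$.

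Now let $A\in\Br_\nr Y_\infty$. By Lemma~\ref{L2.2}(b), applied to the generic fibre of $q$, we have $A=q^*a$ for some $a\in\Br k(X)$. The class $a$ is defined on a dense open subset $X''\subset X'$. For almost all $v$ the class $A$ vanishes on $Y_\infty(k_v)$, so by \eqref{5.2} the class $a$ vanishes on $X''(k_v)$. It follows from (H1) that $a\in\Br_\nr X$. As $q(y)\in X(k_\Omega)^{\Br}$, the point $y$ is orthogonal to $A$. This proves \eqref{5.1}.

By functoriality $y$ lies in $Y(k_\Omega)^{\Br}$. Let $T$ be the finite set of places with $\mathcal U_v\ne X(k_v)$. Lemma~\ref{L4.2} yields $m\in U(k)$ and a point of $Y_m(k_\Omega)^{\Br}$ whose components at $v\in T$ lie in $Y^\circ(k_v)$ and map into $\mathcal U_v$. The set $Y_m(k_\Omega)^{\Br}$ is open in $Y_m(k_\Omega)$, so we may move this point into the dense subset $X_{\gamma_m}(k_\Omega)$. Then $\gamma=\gamma_m$ has the required property.
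\end{proof}

\section{The case of rational points}

If the fibre of a fibration over a point is split, then so are the fibres over a dense open subset of the closure of that point. We use this without further comment.

\begin{lem}\label{L6.1}
Let $V$ be as in \S 5, and let $X\to V$ be a fibration with split fibres over all points of codimension one. If the fibres over $V^\circ(k)$ satisfy {\rm(BM)}, then so does $X$.
\end{lem}

\begin{proof}
All fibres are split outside a closed subset $W$ of codimension at least $2$. Let $\gamma$ be as in Theorem~\ref{T5.1}, and extend $X_\gamma\to S$ to a morphism from a smooth compactification of $X_\gamma$ to $\PP^1$. Its fibres over $S$ are split, and $\PP^1\setminus S$ has degree $2$. Its fibres over the rational points of $\gamma^{-1}(V^\circ)$ satisfy (BM). By result (i) of \S 1, every $X_\gamma$ satisfies (BM), and the lemma follows from Theorem~\ref{T5.1}.
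\end{proof}

We now admit non-split divisors, by fixing the values of their equations one at a time.

\begin{thm}\label{T6.1}
Let $\B f=(f_1,\dots,f_u)$ and $\B g=(g_1,\dots,g_l)$ be polynomials of degree at most $d$ over a number field $k$, with $\rho(\B f,\B g)\ge\rho_1(d,u+l)$. Let $V$ be the variety $\B f=0$. Let $h_1,\dots,h_r$ be functions of the shape
\begin{equation}\label{6.1}
h_i=g_{j(i)}-\psi_i(g_1,\dots,g_{j(i)-1}),
\end{equation}
where the $\psi_i$ are polynomials over $k$. Suppose that the indices $j(i)$ are distinct, or that $k=\Q$. Let $X\to V$ be a fibration whose fibres are split over all points of codimension one at which $h_1\cdots h_r\ne0$. If the fibres over $V^\circ(k)$ satisfy {\rm(BM)}, then so does $X$.
\end{thm}

\begin{proof}
We use induction on $l$, the case $l=0$ being Lemma~\ref{L6.1}. Let $l\ge1$. Consider the morphism $X\to\A^1$ given by $g_1$, and extend it to a morphism $X^c\to\PP^1$ on a smooth compactification. For a point $a\in\A^1$, let $V_a$ be the variety $\B f=0$, $g_1=a$ over $k(a)$. It is rationally connected by Lemma~\ref{L2.2}. Taking for $a$ the generic point, we see that the generic fibre of $X^c\to\PP^1$ is rationally connected.

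Let $a$ be a closed point. Then $V_a$ is a prime divisor of $V$, and it is geometrically integral over $k(a)$. By Lemma~\ref{L2.1} the map $(g_2,\dots,g_l)\colon V_a\to\A^{l-1}_{k(a)}$ is surjective, so no $h_i$ with $j(i)\ge2$ vanishes identically on $V_a$. The remaining $h_i$ have the form $g_1-a_i$ with $a_i\in k$. If $a$ is none of the $a_i$, the fibre over the generic point of $V_a$ is split. Then $X_a$, and hence $X_a^c$, is split over $k(a)$.

The non-split fibres of $X^c\to\PP^1$ therefore lie over $\infty$ and the $a_i$. These points are rational, and there are at most two of them if the $j(i)$ are distinct.

Choose a closed subset $W\subset V$ of codimension at least $2$ such that all fibres are split outside $W\cup\{h_1\cdots h_r=0\}$. For all but finitely many $a\in k$, the map $X_a\to V_a$ is a fibration, $X_a^c$ is a smooth compactification of $X_a$, the set $V^\circ$ meets $V_a$, and $W\cap V_a$ has codimension at least $2$ in $V_a$. If also $a\neq a_i$ for all $i$, the induction hypothesis applies to the systems $(\B f,g_1-a)$ and $(g_2,\dots,g_l)$, and shows that $X_a^c$ satisfies (BM). The theorem now follows from result (i) or result (ii) of \S 1.
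\end{proof}

For case (B) of Theorem~\ref{T1} we need a version of Schmidt's regularisation procedure \cite{Sch}. We use the theorem of Baily and Lampert \cite{BL} that a form $H$ of degree $e\ge2$ over $\Q$ is a sum of $O_e(\rho(H))$ products of two rational forms of lower degree.

\begin{lem}\label{L6.2}
Given $d$ and $R$, there are numbers $l_0$ and $\rho_2$ with the following property. Let $\B f=(f_1,\dots,f_u)$ and $P_1,\dots,P_r$ be rational forms of degree at most $d$, with $u+r\le R$ and $\rho(\B f)\ge\rho_2$. Then there are rational forms $g_1,\dots,g_l$ of degree at most $d$, with $l\le l_0$, such that $\rho(\B f,\B g)\ge\rho_1(d,u+l)$ and each $P_i$ lies in $\Q[\B f,\B g]$.
\end{lem}

\begin{proof}
Begin with $\B g=(P_1,\dots,P_r)$. Suppose that $\rho(\B f,\B g)<\rho_1(d,u+l)$, and assume for the moment that
\begin{equation}\label{6.2}
\rho(\B f)\ge(u+l+1)\rho_1(d,u+l).
\end{equation}
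Then some non-trivial combination $H$ over $\overline\Q$ of the forms of some degree $e$ has $\rho(H)<\rho_1(d,u+l)$. The span of the conjugates of its coefficient vector is defined over $\Q$. It therefore contains a non-zero rational vector, which is a linear combination of at most $u+l$ conjugates. The codimension of an intersection of cones is at most the sum of their codimensions, so the corresponding rational form $H'$ has $\rho(H')\le(u+l)\rho(H)$.

By \eqref{6.2}, some $g_j$ occurs in this combination with non-zero coefficient. If $e=1$, then $H'=0$ and we delete $g_j$. Otherwise we write $H'$ as a sum of products by \cite{BL}, and replace $g_j$ by the factors. In both cases the new algebra $\Q[\B f,\B g]$ contains the old one.

Let $l_e$ be the number of forms of degree $e$ in $\B g$. Each step lowers $(l_d,\dots,l_1)$ lexicographically, and raises $l$ by an amount bounded in terms of $d$, $R$ and $l$. The sequences of vectors obeying these two rules form a finitely branching tree with no infinite branch. This tree is finite, so $l$ never exceeds some $l_0(d,R)$. Hence \eqref{6.2} holds at every step if $\rho_2=(R+l_0+1)\rho_1(d,R+l_0)$, and the process ends with the desired system.
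\end{proof}

We can now deduce Theorem~\ref{T1}. After discarding linear equations, we may assume that $B\subset\PP^{n-1}$ is defined by forms $f_1,\dots,f_u$ of degree at most $\delta$, with $u\le\delta$. As $\dim B\ge3$, the group $\Pic B$ is generated by $\mathcal O(1)$, and $B$ is projectively normal. The components of $D$ are thus cut out on $B$ by forms $P_1,\dots,P_r$ of degree at most $\delta$, with $r\le\delta$.

Suppose that $R$ forms in $n$ variables have a Jacobian of full rank at every non-trivial common zero. Then they constitute a system of rank at least $n-R$. Indeed, if $H$ is a non-trivial combination of those of one degree, then the cone $\nabla H=0$ contains no such zero, and so has dimension at most $R$. Consequently $\rho(\B f)\ge n-u>\dim B$, and in case (A) we have $\rho(\B f,P_1,\dots,P_r)>\dim B-r$.

Let $V$ be the affine cone over $B$, let $X_1\subset X$ be the open set on which $\varphi$ is smooth, and put
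\begin{equation}\label{6.3}
\widetilde X=X_1\times_B(V\setminus\{0\}).
\end{equation}
Then $\widetilde X\to V$ is a fibration. The morphism $\varphi$ is flat over points of codimension one, so a split fibre over such a point remains split in $X_1$. Hence the fibres of $\widetilde X\to V$ are split over the points of codimension one at which $P_1\cdots P_r\ne0$. Moreover $\widetilde X\to X_1$ is a Zariski locally trivial $\mathbb G_m$-bundle, so the two varieties have the same unramified Brauer group. Therefore
\begin{equation}\label{6.4}
\text{the image of $\widetilde X(k_\Omega)^{\Br}$ is dense in $X(k_\Omega)^{\Br}$,}
\end{equation}
and it suffices to prove (BM) for $\widetilde X$. In case (A) this is Theorem~\ref{T6.1} with $g_i=h_i=P_i$, provided that $N(\delta)\ge\rho_1(\delta,2\delta)+\delta$.

In case (B), apply Lemma~\ref{L6.2} with $d=\delta$ and $R=2\delta$, and suppose that $N(\delta)>\max(l_0,\rho_2)$. Order the $g_j$ by non-decreasing degree. Modulo $\B f$, each $P_i$ is a linear combination of the $g_j$ of degree $\deg P_i$, plus a sum of products of at least two $g_j$ of lower degree. If the linear combination were zero, the component $P_i=0$ of $D$ would be singular along $B\cap\{\B g=0\}$. This set is non-empty and has codimension at most $l_0$ in $B$, contrary to the hypothesis. Let $j(i)$ be the largest index occurring in the linear combination. Then $P_i$ agrees on $V$ with a non-zero multiple of a function of the shape \eqref{6.1}, and Theorem~\ref{T6.1} applies. This completes the proof of Theorem~\ref{T1}.

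\section{The case of zero-cycles}

Say that a smooth projective variety $Z$ over a number field $k$ satisfies (E$'$) if the image of $Z(k_\Omega)^{\Br}$ in $\widehat{\CH}_{0,\B A}(Z)$ is contained in the image of $\widehat{\CH}_0(Z)$. Clearly (E) implies (E$'$). We use the following case of a theorem of Harpaz and Wittenberg \cite[Theorem 8.3]{HW}.
\begin{itemize}
\item[(iii)] Let $Z$ be smooth, projective and geometrically integral, and let $Z\to\PP^1$ be dominant with rationally connected generic fibre. If the fibres over all but finitely many closed points satisfy (E$'$) over their residue fields, then $Z$ satisfies (E).
\end{itemize}

\begin{lem}\label{L7.1}
Under the hypotheses of Theorem~\ref{T2}, the variety $X$ satisfies {\rm(E$'$)}.
\end{lem}

\begin{proof}
The variety $X$ is rationally connected. Hence the $R$-equivalence classes in each $X(k_v)$ are open \cite{Ko99}, and for almost all $v$ the degree map on $\CH_0(X_{k_v})$ is injective \cite[Theorem 5]{KS}. The map $X(k_\Omega)\to\CH_{0,\B A}(X)$ is therefore locally constant.

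Form $\widetilde X\to V$ as in \eqref{6.3}, with $V^\circ$ lying over $B^\circ$, and let $x\in X(k_\Omega)^{\Br}$. By \eqref{6.4} and Theorem~\ref{T5.1}, we may assume without changing the class of $x$ that it is the image of a point $y\in\widetilde X_\gamma(k_\Omega)^{\Br}$ for some $\gamma$. Let $Z$ be a smooth compactification of $\widetilde X_\gamma$ to which the morphisms to $\PP^1$ and to $X$ extend. The fibres of $Z\to\PP^1$ over the closed points of $\gamma^{-1}(V^\circ)$ satisfy (E) by hypothesis, so $Z$ satisfies (E) by (iii). Thus the class of $y$ comes from $\widehat{\CH}_0(Z)$. On pushing forward to $X$, we find that the class of $x$ comes from $\widehat{\CH}_0(X)$.
\end{proof}

We conclude with a device of Liang \cite{Li1}. The hypotheses of Theorem~\ref{T2} persist over every finite extension of $k$. By Lemma~\ref{L7.1}, all closed fibres of $X\times\PP^1\to\PP^1$ therefore satisfy (E$'$), and (iii) shows that $X\times\PP^1$ satisfies (E). The projection to $X$ induces isomorphisms on Brauer groups and on Chow groups of zero-cycles, so $X$ satisfies (E) as well. This proves Theorem~\ref{T2}.

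\end{document}
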